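\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{setup}[thm]{Set-Up}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

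\begin{document}

\title{The Gonality of Severi Curves on K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,L)$ be a very general primitively polarized K3 surface of genus $g$, and let $N_g$ be the number of rational curves in $|L|$. Chen, Greer and Yang showed that the curve parametrizing nodal elliptic curves in $|L|$ has total geometric genus at least $e^{C\sqrt g}$. We determine the \emph{gonality} of this curve up to a polynomial factor: it lies between $cg^{-6}N_g$ and $gN_g$, so its logarithm is $4\pi\sqrt g+O(\log g)$. We also prove exponential lower bounds in every multiple $|mL|$, and for the covering gonality of Severi varieties of higher dimension.
\end{abstract}

\maketitle

\section*{Introduction}

Fix a very general complex K3 surface $X$ with a primitive polarization $L$ of genus $g\ge3$. The integral curves in $|L|$ with $\delta$ nodes form the \emph{Severi variety} $V^{L,\delta}$, of dimension $g-\delta$. For $\delta=g$ it consists of $N_g$ points \cite{YZ96,Bea99,BL00,Ch02}, where
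\[
\sum_{g\ge0}N_gq^g=\prod_{n\ge1}(1-q^n)^{-24},\qquad N_g\asymp g^{-27/4}e^{4\pi\sqrt g}.
\]

The first case of positive dimension is the \emph{Severi curve} $\overline V^{L,g-1}\subset|L|$. Chen, Greer and Yang \cite{CGY} proved that the geometric genera of its components add up to at least $e^{C\sqrt g}$. Bruno and Lelli-Chiesa \cite{BLC21} proved that it is connected, and that $V^{L,\delta}$ is irreducible for $g\ge5$ and $\delta\le g-4$. Nesterov and Oberdieck \cite{NO21} computed the degree $gN_g$ of the $j$-invariant on it.

A curve of large genus can still be hyperelliptic, so these results give no lower bound for the gonality. By gonality we always mean that of the normalization. Our main theorem says that the $j$-invariant has the least possible degree, up to a power of $g$.

\begin{mainthm}\label{thm:A}
There is an absolute constant $c>0$ such that, on a very general primitively polarized K3 surface of genus $g\ge3$, the Severi curve is irreducible and
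\[
c\,g^{-6}N_g\ \le\ \gon\big(\overline V^{L,g-1}\big)\ \le\ gN_g .
\]
In particular $\log\gon\big(\overline V^{L,g-1}\big)=4\pi\sqrt g+O(\log g)$.
\end{mainthm}

A curve of gonality $d$ has genus at least $2d-3$, so this contains the main theorem of \cite{CGY}. The method is not limited to the primitive class.

\begin{mainthm}\label{thm:B}
Fix $m\ge1$. There is $c_m>0$ such that for all large $g$ and very general $(X,L)$, the locus of integral curves of geometric genus one in $|mL|$ has an irreducible component of gonality at least
\[
c_m\,g^{-6m-7}e^{4\pi m\sqrt g}.
\]
\end{mainthm}

The exponent $4\pi m\sqrt g$ is that of the Yau--Zaslow number attached to a class of square $(mL)^2$.

Ein and Lazarsfeld \cite{EL20} showed that $\overline V^{L,\delta}$ contains no lines once $\delta\gtrsim g-\sqrt{g/2}$, and asked about its hyperbolicity properties. The \emph{covering gonality} of a variety is the least $d$ such that its general point lies on an irreducible curve of gonality at most $d$; see \cite{BDELU17}.

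\begin{mainthm}\label{thm:C}
There is an absolute constant $c>0$ such that for $1\le h\le g$ and very general $(X,L)$, the variety $\overline V^{L,g-h}$ has an irreducible component of covering gonality at least
\[
c\,g^{-14}e^{4\pi\sqrt g/h}.
\]
\end{mainthm}

For $h\ne2,3$ the component is the whole variety, by Theorem~\ref{thm:A} and \cite{BLC21}. The bound tends to infinity throughout the range $h\le\sqrt g/(2\log g)$. It concerns curves through a general point; we do not prove that \emph{all} curves in $\overline V^{L,g-h}$ have large genus.

Here is an outline of the proof. As in \cite{BL00,Ch02}, we degenerate $X$ to an elliptic K3 surface. The limit of an elliptic curve in $|L|$ then has one partition attached to each of the $24$ nodal fibers, a fact that goes back to Bryan and Leung. We study what happens when the genus one part of the curve comes within distance $|t|$ of a nodal fiber, where $t$ is the degeneration parameter. It turns out that it can exchange a box with the partition there. As a result, paths in the graph of $24$-tuples of partitions lift to the Berkovich analytification of the Severi curve. A theorem of Morris and Sinclair \cite{MS04} on the knapsack problem shows that this graph has no small separator, and this bounds the gonality. The last step adapts the arguments relating gonality to treewidth and expansion in \cite{DG20,AK16,CKK15}. Our coordinates near a nodal fiber are a version of the focus-focus model of \cite{KS06}.

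\section{Severi curves and elliptic K3 surfaces}

\subsection{Deformations of stable maps.}
We use the following standard consequence of the reduced deformation theory; see \cite{MPT10} and \cite[\S2.3]{CGL22}.

\begin{lem}\label{lem:def}
Let $\cX\to T$ be a smooth projective family of K3 surfaces over a smooth variety or over $\Spec\C[[t]]$, and let $\cL$ be a line bundle on $\cX$. The stack of genus $h$ stable maps to the fibers in the class $\cL$ has dimension at least $h+\dim T$ at every closed point. At an unramified map whose domain has smooth components, it is smooth over $T$ of relative dimension $h$.
\end{lem}

\subsection{Elliptic K3 surfaces.}
We call an elliptic K3 surface $\pi\colon X_0\to\PP^1$ \emph{nodal} if it has a section $S$ and $24$ nodal fibers. We write $F$ for the fiber class. The class $S+kF$ has genus $k$ and is ample for $k\ge3$. The monodromy group of $\pi$ is $\mathrm{SL}_2(\Z)$.

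\begin{lem}\label{lem:two}
For each $s\ge0$ there is a nodal elliptic K3 surface with sections $S_1,S_2$ such that $S_1\cdot S_2=s$ and $S_1,S_2,F$ is a basis of the Picard group.
\end{lem}

\begin{proof}
The K3 surfaces with Picard lattice $U\oplus\langle-2s-4\rangle$ are the very general points of a divisor in the moduli space of elliptic K3 surfaces with a section. Their fibers are irreducible. A generator of the Mordell--Weil group has height $2s+4$, so it meets the zero section in $s$ points.

It remains to avoid cuspidal fibers. The surfaces $y^2=x^3+A(u)x+B(u)$ for which $A$ and $B$ have a common zero form an irreducible divisor. It contains the surface $y^2=x^3+u^{12}-u$, which has Picard number two \cite{Ko92}. It therefore differs from every component of the first divisor.
\end{proof}

\begin{definition}
A \emph{transverse multisection of degree $m$} is a map $\nu\colon\Gamma\cong\PP^1\to X_0$, birational onto its image, such that $\pi\nu$ has degree $m$ and is \'etale over the $24$ critical values of $\pi$.
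\end{definition}

\begin{lem}\label{lem:multi}
For each $m\ge1$ there is a nodal elliptic K3 surface with a transverse multisection whose class is $mS+e_mF$ for some integer $e_m$.
\end{lem}

\begin{proof}
Assume $m\ge2$, and take a nodal surface with a non-torsion section $P$. The number $(nP)\cdot S$ grows quadratically in $n$. At any given point of the base, the local intersection number takes at most one nonzero value as $n$ varies. So $P$ is torsion in infinitely many fibers. After replacing $P$ by a multiple, we may assume that it meets $S$ in $m-1$ distinct smooth fibers.

Use these points to glue the sections $P,2P,\dots,(m-1)P,-\binom m2P$ into a chain. The result is a stable map of genus zero, isolated because a K3 surface is not uniruled. The sections add up to zero, so its class lies in $\langle S,F\rangle$. By Lemma~\ref{lem:def} it deforms to a nearby nodal surface with Picard group $\langle S,F\rangle$. No proper initial part of the chain has its class in $\langle S,F\rangle$, so every node is smoothed. Being birational onto the image and being \'etale over the critical values are open conditions.
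\end{proof}

\subsection{The degeneration.}

\begin{setup}\label{setup}
Let $X_0$ be a nodal elliptic K3 surface with a transverse multisection $\Gamma$ of degree $m$. Let $p_1,\dots,p_r\in\Gamma$, where $r=24m$, be the points over the critical values. Let $k\ge2$. Let $\cX$ be a smooth projective deformation of $X_0$ over $R=\C[[t]]$ such that $\nu_*[\Gamma]+kF$ extends to a line bundle $\cL$, while $F$ does not extend modulo $t^2$.

Let $K$ be the completed algebraic closure of $\C((t))$, with valuation $v(t)=1$, and put $X=\cX_K$. No nonzero multiple of $F$ is the specialization of a class on $X$. A \emph{Severi curve} on $X$ is the normalization of a one-dimensional component of the coarse space of genus one stable maps in the class $\cL$ whose general member has smooth domain and is birational onto its image.
\end{setup}

Let $P_r(k)$ be the number of $r$-tuples of partitions of total size less than $k$. Sections \ref{sec:local}--\ref{sec:sep} prove the following result, from which we then deduce Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}.

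\begin{thm}\label{thm:main}
In Set-Up~\ref{setup} there is a Severi curve $B$ with
\[
\gon(B)\ge c\,r^{-5}k^{-6}P_r(k),
\]
where $c>0$ is absolute. If $m=1$, then $B$ is the only Severi curve, and its general member is unramified.
\end{thm}

A curve mapping to $X_0$ is \emph{vertical} if it is contracted in $\PP^1$. We say that a stable map to $X_0$ is \emph{based on $\Gamma$} if it consists of $(\Gamma,\nu)$ and of disjoint connected vertical curves, each attached at a single point where $\pi\nu$ is \'etale.

\begin{lem}\label{lem:rigid}
Every small deformation in $X_0$ of a stable map based on $\Gamma$ is based on $\Gamma$.
\end{lem}

\begin{proof}
Let $\Delta\subset\PP^1$ be a small closed disc around the image of an attaching point. In a nearby map, the corresponding connected piece over $\Delta$ has degree one. It therefore consists of vertical curves and one section $\sigma$ of $\pi$ over $\Delta$. On $\partial\Delta$ this section is close to the branch of $\Gamma$, which we take as the origin of the fibers.

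The fibers are irreducible, so $\sigma=\exp(\theta)$ for a holomorphic section $\theta$ of the Lie algebra bundle over $\Delta$. On $\partial\Delta$, the section $\theta$ differs from a small one by a single-valued period. This period extends over $\Delta$, since the central fiber is smooth or nodal. After subtracting it, the maximum principle shows that $\theta$ is small on all of $\Delta$. Thus the nearby map has exactly one non-vertical component, and this is a small deformation of $\nu$. It equals $\nu$ because $X_0$ is not uniruled.
\end{proof}

\section{Genus one stable maps near a nodal fiber}\label{sec:local}

We use Berkovich spaces, and refer to \cite{BPR13} for semistable models and the slope formula. We write $f\approx f'$ when $|f/f'-1|<1$ at every point under consideration.

\subsection{Coordinates.}
Let $N$ be a nodal fiber. Its universal cover is an infinite chain $\widetilde N=\bigcup_{l\in\Z}N_l$ of projective lines. Let $\mathfrak Y$ be the corresponding cover of the formal completion of $\cX$ along $N$, and let $T$ be the deck transformation taking $N_l$ to $N_{l+1}$.

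\begin{lem}\label{lem:coord}
There are a function $w$ and meromorphic functions $x_l$, $l\in\Z$, on $\mathfrak Y$ with the following properties.
\begin{enumerate}
\item Modulo $t$, the function $w$ is a local coordinate on $\PP^1$, and $w\circ T=w+t$.
\item The divisor $\{w=lt\}$ is a sum $D_l^++D_l^-$ of Cartier divisors whose special fibers are $\bigcup_{s>l}N_s$ and $\bigcup_{s\le l}N_s$.
\item We have $\operatorname{div}x_l=\sum_{s\ge l}D_s^+-\sum_{s<l}D_s^-$, and $x_l$ restricts to a coordinate on $N_l$.
\item We have $x_{l+1}=x_l/(w-lt)$, and $x_{l+1}\circ T$ is $x_l$ times a unit of $\C[[w,t]]$.
\end{enumerate}
\end{lem}

\begin{proof}
The ideal of $\widetilde N$ is generated by $t$ and a local coordinate on $\PP^1$, so its graded pieces are trivial bundles. Since $H^0(\cO_{\widetilde N})=\C$ and $H^1(\cO_{\widetilde N})=0$, we get $H^0(\cO_{\mathfrak Y})=\C[[w,t]]$ for a lift $w$ of that coordinate. For the same reason, a line bundle on $\mathfrak Y$ of degree zero on every $N_l$ is trivial.

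Write $w\circ T=w+t\eta(w,t)$. The obstruction to extending $\pi$ modulo $t^2$ lies in
\[
H^1(X_0,\pi^*T_{\PP^1})=H^0(\PP^1,T_{\PP^1}\otimes R^1\pi_*\cO)=H^0(\PP^1,\cO).
\]
It is nonzero because $F$ does not extend, so it restricts nontrivially to $N$. This restriction is $\eta(0,0)$ times a generator, so $\eta$ is a unit. Hence the logarithm of $T^*$ is a derivation $t\eta_1\partial_w$ with $\eta_1$ a unit. Replacing $w$ by $\int_0^w dw/\eta_1$ gives (1).

Now $\mathfrak Y$ is a family of nodal curves over $\C[[w,t]]$. As $X_0$ is smooth, the node $N_l\cap N_{l+1}$ persists exactly over a curve $w=c_l(t)$. Translate $w$ so that $c_0=0$. Then $c_l=lt$, and the node cuts $\{w=lt\}$ in two, which gives (2). The only nonzero degrees of $D^+_l$ and $D_l^-$ on the chain are
\[
D_l^\pm\cdot N_l=\pm1,\qquad D_l^\pm\cdot N_{l+1}=\mp1.
\]
So the locally finite divisor $\sum_{s\ge0}D_s^+-\sum_{s<0}D_s^-$ has degree zero on every component, and is the divisor of a function $x_0$. Define the other $x_l$ by the first formula in (4). The remaining assertions follow by comparing divisors.
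\end{proof}

Let $K'\supset K$ be complete and algebraically closed. For the rest of this section, $f\colon E\to X_{K'}$ is a map from a smooth curve of genus one, in the class $\cL$, whose stable limit is based on $\Gamma$.

Suppose that $\nu(p_i)\in N$. Let $E_i\subset E^{\an}$ be the open set of points reducing to $p_i$ or to the vertical curve attached there. Let $\mu_i$ be the degree of that curve over $N$. We lift to $\mathfrak Y$ so that $p_i$ goes to $N_0$. The set $E_i$ has one end. Near it, $w$ is a coordinate with $|w|\to1$, and $x_0\approx u_i$ for a constant $u_i\in\C^*$ that depends only on $\Gamma$. The degree of the lifted limit over $N_l$ is the sum of the degrees of the reductions of $x_l$ at the points of type $2$ where $|x_l|=1$.

\subsection{Trees.}
For a partition $\lambda$ put $M_\lambda=\{\lambda_s-s:s\ge1\}$. These are exactly the sets $M\subset\Z$ for which the function $\one_M(l)-\one_{l<0}$ has finite support and sum zero. Adding a box to $\lambda$ moves an element of $M_\lambda$ from $j-1$ to $j$. Define
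\[
U_\lambda(z)=\prod_{l\in\Z}(z-l)^{\one_{M_\lambda}(l)-\one_{l<0}} .
\]
For a rational function $\psi$, put $\langle\psi\rangle=\sum_{z\ne\infty}z\ord_z\psi$. Then $\langle U_\lambda\rangle=|\lambda|$.

The next lemma recovers the $1$-admissible sequences of \cite{BL00}.

\begin{lem}\label{lem:tree}
If the vertical curve at $p_i$ has genus zero or is empty, there is a partition $\lambda_i$ such that $x_0\approx u_iU_{\lambda_i}(w/t)$ on $E_i$. The degree of the limit over $N_l$ is the number of boxes on the $l$-th diagonal of $\lambda_i$. In particular these degrees determine $\lambda_i$, and $\mu_i=|\lambda_i|$.
\end{lem}

\begin{proof}
Here $E_i$ is an open disc, and $w$ maps it isomorphically onto the open unit disc. So the point $w=lt$ lies on exactly one of $D_l^+$ and $D_l^-$, and it meets that divisor transversally. Let $M$ be the set of $l$ for which it lies on $D_l^+$. The limit meets only finitely many $N_l$, so $\one_M(l)-\one_{l<0}$ has finite support. By Lemma~\ref{lem:coord}(3), $x_0$ is a unit times $\prod(w-lt)^{\one_M(l)-\one_{l<0}}$. Looking at the end of $E_i$, we see that the exponents add up to zero and that the unit is $\approx u_i$. This gives $\lambda_i$.

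At the Gauss point of the disc $|w|\le|t|$ we have $v(x_l)=-l$, and the reduction of $x_0$ has degree $\#\{s\in M:s\ge0\}$. Let $s\in M$ be positive. On the segment from this point to $w=st$, the function $v(x_0)$ grows with slope one, and $v(x_l)=v(x_0)-l$ for $0\le l\le s$. The segment therefore contributes one to each of $N_1,\dots,N_s$. Similarly a negative $s\notin M$ contributes one to each of $N_{s+1},\dots,N_{-1}$. At all other points, $x_l$ has constant reduction or $|x_l|\ne1$. So the degree over $N_l$ is $\#\{s\in M:s\ge l\}$ for $l\ge0$, and $\#\{s\notin M:s<l\}$ for $l<0$. These are the lengths of the diagonals.
\end{proof}

\subsection{Cycles.}
Now suppose that the vertical curve at $p_i$ contains a cycle whose class in $\pi_1(N)=\Z$ is $\pm a$, with $a\ge1$. We call $a$ the \emph{winding number}. Then $E=\mathbb G_m/q^\Z$ is a Tate curve. Put $\ell=v(q)=-v(j(E))>0$.

We choose the coordinate $\xi$ on $\mathbb G_m$ so that $E_i$ is the complement of a closed disc $|\xi-1|\le\rho$ with $\rho<1$, and so that the lift of $f$ turns $\xi\mapsto q\xi$ into $T^a$. Thus
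\begin{equation}\label{eq:period}
w(q\xi)=w(\xi)+at,\qquad x_0(q\xi)\approx\varepsilon\,x_0(\xi)\prod_{s=1}^a\big(w(\xi)+st\big)
\end{equation}
for some $\varepsilon\in\C^*$. Consider the regions
\[
\Sigma=\{|\xi|=1,\ |\xi-1|>\rho\},\qquad \cA_+=\{|q|<|\xi|<1\},\qquad \cA_-=q^{-1}\cA_+ .
\]

\begin{lem}\label{lem:w}
There is $\kappa\in K'$ with $|\kappa|<1$ such that $|w-\kappa|<|t|$ on $\cA_+$ and $|w-\kappa+at|<|t|$ on $\cA_-$. The function $w$ maps $\Sigma$ isomorphically onto the complement of these two discs in the open unit disc, and
\[
\xi\approx\frac{w-\kappa}{w-\kappa+at}\quad\text{on }\Sigma .
\]
\end{lem}

\begin{proof}
Let $\partial=\xi\,d/d\xi$ and
\[
\zeta(\xi)=\sum_{n\ge0}\frac{q^n\xi}{1-q^n\xi}-\sum_{n\ge1}\frac{q^n/\xi}{1-q^n/\xi}.
\]
Then $\zeta(q\xi)=\zeta(\xi)+1$. Near the end of $E_i$ we have $|w|=\rho/|\xi-1|$. Since the residue characteristic is zero, the principal part of $w$ at the removed disc is that of $\sum_{n\ge1}\alpha_n\partial^{n-1}\zeta$, for some $\alpha_n$ with $|\alpha_1|=\rho$ and $|\alpha_n|\le\rho^n$.

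The difference between $w$ and this sum changes by a constant under $\xi\mapsto q\xi$. It therefore extends to all of $\mathbb G_m$, and its Laurent series shows that it is a constant $\kappa$. Hence $\alpha_1=at$ and $\rho=|t|$.

On $\cA_+$ we have $|\partial^{n-1}\zeta|<1$, which gives the estimates on $\cA_\pm$. On $\Sigma$ we have $|\partial^{n-1}\zeta|\le|1-\xi|^{-n}$, which gives
\[
w-\kappa\approx\frac{at\,\xi}{1-\xi},\qquad w-\kappa+at\approx\frac{at}{1-\xi}.
\]
By the slope formula, $w$ takes each value in the stated complement exactly once on $\Sigma$.
\end{proof}

The Gauss point of the disc $|w|\le|t|$ has a unique preimage in $\Sigma$. Let $\psi(z)$ be the reduction of $x_0/u_i$ at that point, where $z$ is the reduction of $w/t$. When $|\kappa|\le|t|$, let $\gamma$ be the reduction of $\kappa/t$.

\begin{prop}\label{prop:three}
Exactly one of the following holds.
\begin{enumerate}
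\item[(F)] $|\kappa|>|t|$. There are a partition $\lambda$ and an integer $\beta\ge1$ such that
\[
\psi=U_\lambda,\qquad \mu_i=|\lambda|+a\beta,\qquad \ell<a/\beta .
\]
\item[(N)] $|\kappa|\le|t|$ and $\gamma\notin\Z$. There are a partition $\lambda$ and an integer $\beta\ge1$ such that
\[
\psi=U_\lambda\cdot\Big(\frac{z-\gamma}{z-\gamma+a}\Big)^{\beta},\qquad \mu_i=|\lambda|+a\beta,\qquad \ell=a/\beta .
\]
Moreover $q^\beta/t^a$ reduces to $\varepsilon Q_\lambda(\gamma)$, where $Q_\lambda$ is the rational function
\[
Q_\lambda(z)=\prod_{l\in\Z}(z-l)^{\one_{M_\lambda}(l-a)-\one_{M_\lambda}(l)} .
\]
It has a pole of order $a$ at infinity.
\item[(H)] $|\kappa|\le|t|$ and $\gamma=j\in\Z$. The zeros and poles of $\psi$ are integers, and $\psi(\infty)=1$. The numbers $d_l=\ord_l\psi+\one_{l<0}$ lie in $\{0,1\}$ for $l\ne j,j-a$, and
\[
\text{either}\quad -d_{j-a}=a/\ell=d_j\qquad\text{or}\quad -d_{j-a}<a/\ell<d_j .
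\]
\end{enumerate}
\end{prop}

\begin{proof}
In cases (F) and (N), the function $w$ takes no value in $t\Z$ on $\cA_\pm$, and it takes each such value once on $\Sigma$. Define $M$ as in Lemma~\ref{lem:tree}. Then $x_0$ is a unit times $\prod(w-lt)^{\one_M(l)-\one_{l<0}}$ on $\cA_-\cup\Sigma\cup\cA_+$.

Each $|w-lt|$ is constant on $\cA_+$ and on $\cA_-$. So by \eqref{eq:period}, $|x_0|$ is proportional to the same power $|\xi|^\beta$ on both annuli. The slope formula now shows that $M=M_\lambda$ for a partition $\lambda$, and that
\[
x_0\approx u_i\,U_\lambda(w/t)\,\xi^\beta\quad\text{on }\cA_-\cup\Sigma\cup\cA_+ .
\]
With Lemma~\ref{lem:w} this gives the formulas for $\psi$. Substituting $\xi\in\cA_-$ in \eqref{eq:period} gives
\[
q^\beta\approx\varepsilon\,\frac{U_\lambda(\kappa/t-a)}{U_\lambda(\kappa/t)}\prod_{s=0}^{a-1}(\kappa-st)=\varepsilon\,t^aQ_\lambda(\kappa/t).
\]
Put $\omega=\min(v(\kappa),1)$. Then $\beta\ell=a\omega$, which proves $\beta\ge1$ and the assertions on $\ell$ and $q$.

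We compute $\mu_i$ on the fundamental domain $\Sigma\cup\cA_+$. Counting as in Lemma~\ref{lem:tree}, $\Sigma$ contributes $|\lambda|+\beta$, the extra $\beta$ coming from the factor $\xi^\beta$ at the Gauss point of $|\xi|=1$. On $\cA_+$ we have $v(x_l)=\beta v(\xi)-l\omega$. So $\cA_+$ contributes $\beta$ for each of $l=1,\dots,a-1$. The total is $|\lambda|+a\beta$.

In case (H), the same argument on $\Sigma$ alone gives $x_0\approx u_i\psi(w/t)$, with $\psi$ of the stated form. On $\cA_+$ the function $x_j$ has no poles, by Lemma~\ref{lem:coord}(3). Along the skeleton of $\cA_+$, the valuation $v(x_j)$ is therefore a concave function of $v(\xi)\in[0,\ell]$. At $0$ it has value $-j$ and slope $d_j$. Since $x_j(q\xi)$ is a unit times $x_{j-a}(\xi)$, at $\ell$ it has value $a-j$ and slope $-d_{j-a}$. Its average slope is thus $a/\ell$, and concavity gives the alternative.
\end{proof}

\subsection{The equation of the curve.}
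The affinoid $\Omega=\{|x_0|=1,\ |w|\le|t|\}$ embeds in $X^{\an}$. Its reduction is $\mathbb G_m\times\mathbb A^1$, with coordinates $x$ and $z$. Trivialize $\cL$ on $\Omega$, and scale an equation of $f_*[E]$ to have supremum norm one there. Its reduction is a Laurent polynomial $\Theta(x,z)$, well defined up to a scalar.

\begin{lem}\label{lem:theta}
Suppose that each vertical curve over $N$ is a tree or has winding number at least one. Then the curve $\Theta=0$ consists of
\begin{itemize}
\item one graph for each $p_i$ on $N$, namely $x=u_iU_{\lambda_i}(z)$ if $E_i$ is a disc, and $x=u_i\psi(z)$ otherwise;
\item lines $z=z_0$ with $z_0\in\Z$, and in case \textup{(N)} possibly with $z_0\in\gamma+\Z$.
\end{itemize}
In particular $\Theta$ is defined over $\C$, unless we are in case \textup{(N)} with $\gamma\notin\C$.
\end{lem}

\begin{proof}
The components of $\Theta=0$ come from the points of type $2$ of the $E_i$ at which, for some $l$, we have $|x_l|=1$ and $|w|\le|t|$, and the reduction of $(x_l,w/t-l)$ is nonconstant. In a disc $E_i$, or in $\Sigma\cup\cA_+$, the reduction of $w/t$ is nonconstant at just one point. There $v(x_l)=-l$, so $l=0$ and we get the graph. Any other point with $|w|\le|t|$ lies in $\cA_+$ or in an open disc $|w-w_0|<|t|$. If such a disc misses $t\Z$, then each $x_l$ is a unit on it, and it contributes nothing.
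\end{proof}

\section{Paths in the Severi curve}\label{sec:paths}

\subsection{Monotone paths.}
Let $B$ be a Severi curve on which the $j$-invariant $J\colon B\to\PP^1$ is nonconstant. Every non-classical point $b\in B^{\an}$ gives a map $E\to X_{K'}$, where $K'$ is the completed algebraic closure of the residue field of $b$.

Consider the ray in $\PP^{1,\an}$ formed by the Gauss points of the discs $|J|\le|t|^{-\ell}$, for $\ell\ge0$. A \emph{monotone path} is a path in $B^{\an}$ that $J$ maps homeomorphically onto a segment of this ray. As $J$ is finite, a germ of a monotone path can be continued as far along the ray as we wish.

Suppose that $B$ maps to the generic fiber of a proper scheme over the valuation ring of $K$. We use the following standard property of the reduction map.
\begin{itemize}
\item[($*$)] If $b$ reduces to a closed point, then the reduction is constant near $b$. Otherwise $b$ has type $2$, and its directions correspond to the places of its reduced residue field. On an initial open segment in each direction, the reduction is constant and equals the specialization at that place.
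\end{itemize}
This applies to the stable limit, since the space of stable maps is proper over $R$. It also applies to $\Theta$, by choosing a basis of $H^0(X,\cL)$ that is orthonormal for the supremum norm on $\Omega$.

\begin{definition}
A point $b\in B^{\an}$ is a \emph{hub} if its stable limit is based on $\Gamma$ and has a component mapping by an isogeny onto the fiber over a transcendental point of $\PP^1$.

A point $b$ has \emph{type $(i,a)$} if its stable limit is based on $\Gamma$ and has a cycle of winding number $a\ge1$ at $p_i$. Such a point is a \emph{switch} with data $(i,a,\beta,\lambda)$ if it is in case (N) of Proposition~\ref{prop:three} with $\gamma\notin\C$.
\end{definition}

At a hub, all vertical curves other than the genus one component are trees attached at the $p_i$. Lemma~\ref{lem:tree} gives a tuple $\bl=(\lambda_1,\dots,\lambda_r)$, the \emph{label} of the hub. The isogeny has degree $n=k-|\bl|\ge1$. Its \emph{content} is the largest $e$ such that it factors through multiplication by $e$, and the hub is \emph{cyclic} if $e=1$. A hub lies over the endpoint $\ell=0$ of the ray, so there are finitely many hubs.

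\begin{lem}\label{lem:persist}
Suppose that a monotone path contains a point of type $(i,a)$. Then all its points with $\ell>0$ have type $(i,a)$, with the same $\mu_i$ and the same partitions $\lambda_{i'}$ for $i'\ne i$. If the path has a point with $\ell=0$, that point is a hub with the same $\lambda_{i'}$.
\end{lem}

\begin{proof}
By ($*$), it suffices to follow the data in one-parameter families of stable maps to $X_0$. They are preserved under specialization, since $\lambda_{i'}$ is determined by the degrees of the lifted tree.

Now let the special member have type $(i,a)$. By Lemma~\ref{lem:rigid} the general member is based on $\Gamma$. Its trees lie over critical values, so they stay attached at the $p_{i'}$ and have the same degrees for $i'\ne i$. If $\ell>0$, the general member has a cycle. Its winding number is $a\ne0$, so it lies in $N$ and is attached at $p_i$.

If $\ell=0$, the general member has a smooth component of genus one with transcendental $j$-invariant. If this component were contracted, or mapped into $N$, the winding number of the limit would be zero. So it maps by an isogeny onto a smooth fiber with transcendental $j$-invariant.
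\end{proof}

\subsection{Exchanging boxes.}

\begin{prop}\label{prop:moves}
Fix $i$. There exist monotone paths as follows. Along each of them the $\lambda_{i'}$ with $i'\ne i$ are constant.
\begin{enumerate}
\item From any hub with label $\bl$, degree $n$ and content $e$, a path to a switch with data $(i,e,n/e,\lambda_i)$. Its interior points are in case \textup{(F)} with partition $\lambda_i$.
\item From any switch with data $(i,a,\beta,\lambda)$, a path to a hub with $\lambda_i=\lambda$. The hub is cyclic if $\gcd(a,\beta)=1$. The interior points are in case \textup{(F)} with partition $\lambda$.
\item Let $\beta\ge1$, $j\in M_\lambda$ and $j-a\notin M_\lambda$. Define $\lambda'$ by replacing $j$ with $j-a$ in $M_\lambda$. From any switch with one of the data
\[
(i,a,\beta,\lambda),\qquad (i,a,\beta+1,\lambda'),
\]
there is a path to a switch with the other. Its interior points are in case \textup{(H)}, with $\{l:d_l\ge1\}=M_\lambda$.
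\end{enumerate}
\end{prop}

\begin{proof}
In each case we choose a direction at the starting point and continue along any monotone path. Lemma~\ref{lem:persist} applies to this path. By Lemma~\ref{lem:theta}, $\Theta$ determines $\psi$ along it.

By ($*$), $\Theta$ takes a constant value $\Theta_*$ on an initial open segment. Let $\psi_*$ be the corresponding function. Suppose that the maximal such segment ends at a point with $\ell>0$; we call this point the \emph{exit}. By ($*$) again, $\Theta$ is not defined over $\C$ at the exit, and it specializes to $\Theta_*$. So the exit is a switch, and $\psi_*$ is obtained from its function $\psi$ by specializing $\gamma$ to a point of $\C\cup\{\infty\}$.

For (1) and (2) we need two facts about the case $\psi_*=U_\lambda$, where $\mu_i=|\lambda|+a\beta$ and $\beta\ge1$.
\begin{enumerate}
\item[(i)] \emph{A point with $\psi=U_\lambda$ and $\ell\le a$ is in case \textup{(F)}, and so has $\ell<a/\beta$.} In case (N), $\psi$ has a zero outside $\Z$. In case (H), the conditions $d_j,d_{j-a}\in\{0,1\}$ force $a/\ell<1$.
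\item[(ii)] \emph{An exit has data $(i,a,\beta,\lambda)$.} A specialization at a finite value of $\gamma$ has $\langle\psi_*\rangle=\mu_i>|\lambda|$. So $\gamma$ specializes to $\infty$, and then $\psi_*$ is the function $U$ attached to the partition of the exit.
\end{enumerate}

(1) The isogeny corresponds to a sublattice of index $n$ in the first homology of a fiber over a point of $\Gamma$. The monodromy over $\Gamma$ is all of $\mathrm{SL}_2(\Z)$. Indeed, $\Gamma$ is \'etale over the critical values, so every conjugate of a small loop around one of them lifts to a loop. Hence the monodromy is transitive on sublattices of index $n$ and content $e$. One of these has image of index $e$ in $H_1(N)=\Z$.

There is therefore a direction at the hub in which the attaching point specializes to $p_i$ and the winding number is $a=e$. In this direction $\ell$ increases, and $\mu_i=|\lambda_i|+n$. At the hub $\Theta$ is defined over $\C$, so $\psi_*=U_{\lambda_i}$. By (i) there is an exit with $\ell\le a/\beta$, where $\beta=n/e$. By (ii) it has the required data.

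(2) Take a direction in which $\gamma$ specializes to $\infty$. Since $Q_\lambda$ has a pole there and $J\approx1/q$, the value of $\ell$ decreases. We have $\psi_*=U_\lambda$. By (ii), an exit would have $\ell=a/\beta$, which is the starting value. So the path reaches $\ell=0$ without an exit.

It ends at a hub, where $\Theta$ is defined over $\C$ and hence equals $\Theta_*$. Thus $\lambda_i=\lambda$ and $n=a\beta$. The sublattice has image of index $a$ in $H_1(N)$, and it meets the kernel of this projection in index $\beta$. So its content divides both $a$ and $\beta$.

(3) Take a direction in which $\gamma$ specializes to $j$. The function $Q_\lambda$ has a pole at $j$, and $Q_{\lambda'}$ has a zero there. So $\ell$ decreases from $a/\beta$ for the first data, and increases from $a/(\beta+1)$ for the second. In both cases $\psi_*$ is the function with
\[
d_j=\beta+1,\qquad d_{j-a}=-\beta,\qquad d_l=\one_{M_\lambda}(l)\ \text{ for all other }l .
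\]
The values $d_j$ and $d_{j-a}$ lie outside $\{0,1\}$. So every point with $\psi=\psi_*$ is in case (H) with $\gamma=j$, and satisfies
\[
a/(\beta+1)<\ell<a/\beta .
\]
Hence there is an exit. At the exit, $\gamma$ must specialize to $j$. Comparing $d_j$ and $d_{j-a}$ shows that its data are one of the two listed. As $\ell$ has changed, they are not the starting data.
\end{proof}

\subsection{Lifting the graph of partitions.}
Let $G$ be the graph whose vertices are the $r$-tuples of partitions of total size less than $k$, two tuples being adjacent if they differ by one box. It is connected and has $P_r(k)$ vertices.

We give a \emph{label} in $G$ to each point on a path of Proposition~\ref{prop:moves} with $a=1$. Hubs already have labels. At any other point, take the partitions $\lambda_{i'}$ for $i'\ne i$. As $\lambda_i$, take the partition $\lambda$ in cases (F) and (N), and the partition with $M_\lambda=\{l:d_l\ge1\}$ in case (H). The label depends only on the point.

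\begin{prop}\label{prop:lift}
Let $\bl$ and $\bl'$ be adjacent in $G$. From any cyclic hub labeled $\bl$ there is a path in $B^{\an}$ to a cyclic hub labeled $\bl'$, all of whose points have label $\bl$ or $\bl'$.
\end{prop}

\begin{proof}
Let $i$ be the place where the tuples differ. Apply parts (1), (3) and (2) of Proposition~\ref{prop:moves} in turn, with $a=1$. The integer $\beta$ in part (3) is $k-\max(|\bl|,|\bl'|)$, which is positive.
\end{proof}

\begin{prop}\label{prop:exist}
There is a Severi curve $B$ with a cyclic hub. If $m=1$, it is the only Severi curve, and its general member is unramified.
\end{prop}

\begin{proof}
Consider the stable maps $\Gamma\cup E'\to X_0$ in which $E'$ is attached at a general point of $\Gamma$ and maps by a cyclic isogeny of degree $k$ onto a fiber. They form a curve $H$, which is irreducible by the monodromy argument above. By Lemma~\ref{lem:rigid}, $H$ is open in the space of stable maps to $X_0$. So by Lemma~\ref{lem:def}, it lies in the limit of a one-dimensional component of the space of stable maps to $X$.

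On this component the node is smoothed, because $kF$ does not extend. The general map is birational onto its image, because $\nu(\Gamma)$ has multiplicity one in the limit cycle. We obtain a Severi curve $B$. A point of $B^{\an}$ reducing to the generic point of $H$ is a cyclic hub.

Now let $m=1$. The maps in $H$ are unramified, and hence so is the general member of $B$. Let $B'$ be any Severi curve. Every member of $|\Gamma+kF|$ is the union of the section $\Gamma$ and $k$ fibers, so all stable limits are based on $\Gamma$. The limit of the image of $B'$ in this linear system is a curve. Hence some point of $B'^{\an}$ has a limit containing the fiber over a transcendental point. This point is a hub, and in particular $J$ is nonconstant on $B'$.

Suppose that this hub has content $e>1$. Part (1) of Proposition~\ref{prop:moves} leads to a switch with $a=e$ and $\beta=n/e$, and $e$ divides $\beta$. Move the largest element of $M_\lambda$ up by $a$. Part (3) then leads to a switch with $\beta-1$ in place of $\beta$. Since $\gcd(e,\beta-1)=1$, part (2) leads to a cyclic hub.

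By Proposition~\ref{prop:lift}, $B'$ therefore has a cyclic hub whose partitions are all empty. It reduces to the generic point of $H$. By Lemma~\ref{lem:def} the space of stable maps is smooth over $R$ there. So only one component of the geometric generic fiber has $H$ in its limit, and $B'=B$.
\end{proof}

\section{Separators and gonality}\label{sec:sep}

\subsection{The graph of partitions.}
Given positive weights $a_1,\dots,a_n$ and a bound $A$, the \emph{knapsack graph} is the subgraph of the $n$-cube induced on
\[
\mathcal K=\Big\{y\in\{0,1\}^n:\sum a_sy_s\le A\Big\}.
\]
Consider the lazy random walk on $\mathcal K$ that crosses each edge with probability $1/(2n)$. Morris and Sinclair \cite{MS04} proved that its mixing time is $O(n^{9/2+\epsilon})$ for every $\epsilon>0$, uniformly in the weights and the bound. The mixing time is at least $1/(4\Phi)$, where $\Phi$ is the bottleneck ratio \cite[Theorem 7.4]{LP17}. So there is an absolute constant $c_0>0$ such that
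\begin{equation}\label{eq:MS}
\text{every }U\subset\mathcal K\text{ with }|U|\le|\mathcal K|/2\text{ has at least }c_0n^{-4}|U|\text{ edges leaving it.}
\end{equation}

\begin{lem}\label{lem:sep}
Let $Z$ be a set of vertices of $G$ such that every component of $G-Z$ has at most $P_r(k)/2$ vertices. Then $|Z|\ge c\,r^{-5}k^{-6}P_r(k)$, with $c>0$ absolute.
\end{lem}

\begin{proof}
Write in binary the multiplicity of each part $j$ in each $\lambda_i$. This identifies the vertices of $G$ with a set $\mathcal K$ as above, where $A=k-1$. There is one coordinate, of weight $2^\tau j$, for each triple $(i,j,\tau)$ with $2^\tau j<k$. The number of coordinates is $n\le2rk$.

An edge of the knapsack graph adds $2^\tau$ parts equal to $j$ to $\lambda_i$. We realize it by a path in $G$, adding the parts one at a time and growing each of them from $0$ to $j$. This path has at most $k$ vertices. It is determined by any one of its vertices, together with the position of that vertex and the triple $(i,j,\tau)$. So each vertex of $G$ lies on at most $nk$ of these paths.

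Delete from the knapsack graph the edges whose paths meet $Z$. There are at most $nk|Z|$ of them. Each remaining component is a single vertex or lies in a component of $G-Z$, so it has at most $|\mathcal K|/2$ vertices. Summing \eqref{eq:MS} over these components gives $2nk|Z|\ge c_0n^{-4}|\mathcal K|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}.}
Let $B$ be given by Proposition~\ref{prop:exist}. Suppose that $\varphi\colon B\to\PP^1$ is nonconstant, of degree less than the bound in Lemma~\ref{lem:sep}.

For $y\in\PP^{1,\an}$, let $Z_y$ be the set of labels of the labeled points in $\varphi^{-1}(y)$. Then $|Z_y|\le\deg\varphi$. So $G-Z_y$ has a component $G_y$ containing more than half of the vertices. Any two of the $G_y$ intersect.

The space $\PP^{1,\an}$ is uniquely path connected. The images of the cyclic hubs therefore span a finite tree $\mathcal T$, whose vertices we take to be these images and the branch points. Consider the pairs $(y,b)$ in which $y$ is a vertex of $\mathcal T$ and $b$ is a cyclic hub with label in $G_y$. Such pairs exist, because by Proposition~\ref{prop:lift} every vertex of $G$ labels a cyclic hub. For each pair we have $\varphi(b)\ne y$. Choose a pair for which the component of $\mathcal T-y$ containing $\varphi(b)$ has the fewest vertices, and let $y'$ be the neighbor of $y$ in that component.

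Join the label of $b$ to a vertex of $G_y\cap G_{y'}$ by a path in $G_y$. By Proposition~\ref{prop:lift}, this lifts to a path in $B^{\an}$ from $b$ to a cyclic hub $b'$, with all labels in $G_y$. The lifted path avoids $\varphi^{-1}(y)$. So $\varphi(b')$ and $\varphi(b)$ lie in the same component of $\mathcal T-y$. But $(y',b')$ is again one of our pairs, and its component is strictly smaller. This is a contradiction. \qed

\section{Proofs of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}

Let $X_0$ be a nodal elliptic K3 surface, polarized by $L_0=S+gF$. Choose an arc through $(X_0,L_0)$ in a smooth chart of the moduli space of polarized K3 surfaces of genus $g$. We take its coordinates to be algebraically independent power series, and its tangent vector to be one along which $F$ does not deform. Then $\cX_K$ is a base change of the geometric generic polarized K3 surface. So assertions about the components of its Severi varieties and their gonality hold for a very general complex K3 surface.

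We will use the classical asymptotic formula for colored partitions: for fixed $r$, the number of $r$-tuples of total size $k$ is
\begin{equation}\label{eq:asymp}
\asymp\ k^{-(r+3)/4}\exp\big(\pi\sqrt{2rk/3}\big).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:A}.}
Apply Theorem~\ref{thm:main} with $\Gamma=S$ and $k=g$. It shows that $\overline V^{L,g-1}$ is irreducible, and that its gonality is at least a constant times $g^{-6}P_{24}(g)$. We have $P_{24}(g)\ge N_{g-1}\asymp N_g$.

For the upper bound we recall why $J$ has degree $gN_g$, as computed in \cite{NO21}. All curves in $|L|$ are integral, so $J$ has poles only over the $N_g$ rational curves. These are nodal \cite{Ch02}, and their nodes can be smoothed independently. Near each of them the Severi curve has $g$ smooth branches, each smoothing one node to first order. On each branch $J$ has a simple pole. \qed

\subsection{Proof of Theorem~\ref{thm:B}.}
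Take $X_0$ and $\Gamma$ from Lemma~\ref{lem:multi}. Then $mL_0=\nu_*[\Gamma]+kF$ with $k=mg-e_m$. For large $g$, Theorem~\ref{thm:main} gives a Severi curve $B$. It maps birationally onto a component of the locus of integral curves of geometric genus one in $|mL|$, since that locus has pure dimension one \cite{DS17}. For $r=24m$ we have
\[
\pi\sqrt{2r(k-1)/3}=4\pi m\sqrt g+O_m(1).
\]
The bound now follows from \eqref{eq:asymp}. \qed

\subsection{Proof of Theorem~\ref{thm:C}.}
By Theorem~\ref{thm:A} we may assume $h\ge2$. By shrinking $c$ we may also assume $g\ge3h^2$. The idea is to degenerate the Severi variety so that one component of the limit is built from Severi curves.

Choose $0\le s<h$ such that
\[
k=\frac{g+(h-1)(h-1-s)}{h}
\]
is an integer. Put $k_2=\lfloor k/h\rfloor$ and $k_1=k-(h-1)k_2$. Then $3\le\lfloor g/h^2\rfloor\le k_i\le g$. On the surface $X_0$ of Lemma~\ref{lem:two}, put
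\[
L_1=S_1+k_1F,\qquad L_2=S_2+k_2F,\qquad L=L_1+(h-1)L_2 .
\]
The class $L$ is primitive and ample. Its genus is $hk+(h-1)s-(h-1)^2=g$.

The classes $L_1,L_2,F$ are independent. So there is a deformation over $R$ on which $L_1$ and $L_2$ extend, while $F$ does not extend modulo $t^2$. Identify $K$ with $\C$ as an abstract field, and call the geometric generic fiber $X_1$. By Theorem~\ref{thm:main} and \eqref{eq:asymp}, the classes $L_1$ and $L_2$ on $X_1$ have Severi curves $B_1$ and $B_2$ with
\begin{equation}\label{eq:Bi}
\gon(B_i)\ge c\,g^{-13}e^{4\pi\sqrt g/h}.
\end{equation}
Adding curves maps $B_1\times\Sym^{h-1}B_2$ birationally onto a variety $D\subset|L|$ of dimension $h$.

\medskip\noindent\emph{Step 1: $D$ is a component of a limit of Severi varieties.}
A general member of $B_i$ is unramified, so it has trivial normal bundle. The evaluation map of the universal curve over $B_i$ is therefore \'etale along it. Take general members $C_1$ of $B_1$ and $C_2,\dots,C_h$ of $B_2$. It follows that each $C_l$ with $l\ge2$ meets $C_1$ transversally at some point, and that these points can be chosen distinct. Gluing the normalizations at these points gives an unramified stable map of genus $h$.

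Deform $(X_1,L)$ over a discrete valuation ring to the generic polarized K3 surface. By Lemma~\ref{lem:def}, the space of stable maps is smooth of relative dimension $h$ at our map. On the generic surface every curve in $|L|$ is integral. So the deformed map has irreducible domain, and this domain is smooth because all the nodes were separating. We obtain a component $V$ of the locus of curves of geometric genus $h$. By \cite[Corollary 1.2]{Ch19} its closure is a component of $\overline V^{L,g-h}$. The limit of $V$ has pure dimension $h$ and contains $D$.

\medskip\noindent\emph{Step 2: covering gonality.}
Let $d$ be the covering gonality of $V$. We use the usual specialization argument, as in \cite{GK19}. Let $y$ be a general point of $D$, so that it lies on no other component of the limit. Lift $y$ to a general point of $V$, and take a curve of gonality at most $d$ through that point. The limit of this curve has a component through $y$. This component lies in $D$, and it has gonality at most $d$.

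Lift it birationally to a curve $C\subset B_1\times\Sym^{h-1}B_2$. If $C$ dominates $B_1$, then $\gon(B_1)\le d$, since gonality cannot increase under a dominant map of curves. Otherwise the universal divisor gives a cover of $C$ of degree at most $h-1$ that dominates $B_2$, and then $\gon(B_2)\le(h-1)d$. In both cases \eqref{eq:Bi} gives $d\ge c\,g^{-14}e^{4\pi\sqrt g/h}$. \qed

\section{Open problems}

The two bounds in Theorem~\ref{thm:A} differ by a power of $g$, and we have not determined the exact value.

\begin{problem}
What is the order of growth of $\gon(\overline V^{L,g-1})/N_g$? Does the $j$-invariant compute the gonality when $g$ is large?
\end{problem}

For $m\ge2$, Theorem~\ref{thm:B} is a lower bound for a single component.

\begin{problem}
Does every one-parameter family of integral elliptic curves in $|mL|$ have gonality $e^{(4\pi m+o(1))\sqrt g}$?
\end{problem}

Finally, our paths are controlled by a single cycle. For curves of higher genus several cycles can meet a nodal fiber at once, and the argument of \S\ref{sec:paths} no longer applies. The following strengthening of the last problem in \cite{CGY} therefore remains open.

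\begin{problem}
Fix $h\ge2$. Does \emph{every} irreducible curve in $\overline V^{L,g-h}$ have gonality at least $e^{C\sqrt g}$ for large $g$, with some $C=C(h)>0$?
\end{problem}

\end{document}
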